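\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Circ}{\mathbb{S}}
\newcommand{\SQ}{\mathbb{S}_{\mathbb{Q}}}
\newcommand{\CQ}{\mathbb{C}_{\mathbb{Q}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\numP}{\mathsf{\#P}}
\newcommand{\LNorm}{\#\mathsf{LatticeNorm}(\lambda,b,d,K)}
\newcommand{\LArg}{\#\mathsf{LatticeArg}(\lambda,b,d,\rho)}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}

\title[The computational threshold of the Ising ferromagnet on $\ZZ^d$]{The Lee--Yang edge is the computational threshold for the ferromagnetic Ising model on $\ZZ^d$}
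\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the complexity of approximating the partition function of the ferromagnetic Ising model with a complex external field $\lambda$ on finite subsets of $\ZZ^d$. On general bounded-degree graphs, Buys, Galanis, Patel and Regts showed that hardness sets in at a threshold determined by the regular tree. Their gadgets do not fit in a lattice, and the zeros of the lattice occupy a different arc of the unit circle, which is not known explicitly.

We show that, for every $d\geq2$ and at every temperature, the computational threshold on $\ZZ^d$ is the Lee--Yang edge of $\ZZ^d$ itself. Off the arc bounded by the edge there is a deterministic approximation scheme. On the arc, approximation is $\numP$-hard at all rational points of an open set of full measure. In particular, hardness extends arbitrarily close to the zero-field point $\lambda=1$ at and below the Curie temperature, whereas above it a whole neighbourhood of $\lambda=1$ is tractable. In place of the dynamics of a tree recursion, the proof uses the boundary values of the free energy.
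\end{abstract}

\maketitle

\section{Introduction}

For a graph $G=(V,E)$, an edge interaction $b\in(0,1)$ and an external field $\lambda\in\mathbb{C}$, the partition function of the ferromagnetic Ising model is
\[
Z_G=Z_G(\lambda,b)=\sum_{\sigma:V\to\{+,-\}}\lambda^{|\{v\,:\,\sigma(v)=+\}|}\;b^{|\{uv\in E\,:\,\sigma(u)\neq\sigma(v)\}|}.
\]
In physical units $b=e^{-2\beta}$ and $\lambda=e^{2h}$, where $\beta$ is the inverse temperature and $h$ the magnetic field. Lee and Yang \cite{LY} proved that the zeros of $Z_G$ in $\lambda$ lie on the unit circle. Their aim was to explain the phase transition on $\ZZ^d$, which occurs when the zeros close in on $\lambda=1$.

The same zeros govern approximation algorithms. Liu, Sinclair and Srivastava \cite{LSS} used the interpolation method \cite{Barvinok,PatelRegts} to approximate $Z_G$ on bounded-degree graphs for $|\lambda|\neq1$. Peters and Regts \cite{PetersRegts} extended this to the largest arc around $1$ that is zero-free for all graphs of maximum degree $\Delta$. Buys, Galanis, Patel and Regts \cite{BGPR} proved $\numP$-hardness on a dense subset of the complementary arc, and at all non-real rational points of the circle when $b\leq\frac{\Delta-2}{\Delta}$. There are related results for the independence polynomial \cite{BGGS,dBBGPR} and for complex edge interactions \cite{GGH}.

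All these hardness results, like the sharp thresholds for positive parameters \cite{Weitz,Sly}, reflect phase transitions on trees. They leave open whether the phase transition that Lee and Yang set out to describe has a computational meaning. Hardness is known on planar graphs for complex edge interactions \cite{GGHPotts} and for the hard-core model at large activity \cite{GJM}, but those results do not locate the threshold of a lattice. The difficulty is that $\ZZ^d$ has no one-variable recursion, and little is known rigorously about the model at fields among the zeros, except at very low temperature \cite{BBCKK}.

In this paper we locate the threshold on $\ZZ^d$, for all $d\geq2$ and all temperatures.

\subsection{Our results}
Let $\DD$ be the open unit disc and $\Circ$ the unit circle. Put $\CQ=\mathbb{Q}(i)$ and $\SQ=\Circ\cap\CQ$. A \emph{region} is a finite set $\Lambda\subset\ZZ^d$, which we identify with the subgraph of the lattice that it induces. Fix $d$, a rational $b\in(0,1)$, a field $\lambda\in\CQ$, and constants $K>1$ and $\rho>0$. We consider the lattice versions of the two problems of \cite{BGPR}.

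\begin{description}
\item[\it Name] $\LNorm$.
\item[\it Instance] A region $\Lambda\subset\ZZ^d$, given as a list of sites.
\item[\it Output] A rational number within a factor $K$ of $|Z_\Lambda(\lambda,b)|$.
\end{description}
\smallskip
\begin{description}
\item[\it Name] $\LArg$.
\item[\it Instance] A region $\Lambda\subset\ZZ^d$, given as a list of sites.
\item[\it Output] A rational number within $\rho$ of some argument of $Z_\Lambda(\lambda,b)$.
\end{description}
\smallskip

\noindent In both problems any answer is accepted when $Z_\Lambda(\lambda,b)=0$. An $\mathsf{FPTAS}$ is a deterministic algorithm that solves both, with $K=1+\varepsilon$ and $\rho=\varepsilon$, in time polynomial in $|\Lambda|/\varepsilon$.

The \emph{Lee--Yang edge} and the \emph{Lee--Yang arc} of the lattice are
\[
\theta_c=\inf\{\theta>0: Z_\Lambda(e^{i\theta},b)=0\text{ for some region }\Lambda\},\qquad
\Ac=\{e^{i\theta}:\theta_c\leq\theta\leq2\pi-\theta_c\}.
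\]
Both depend on $d$ and $b$, and a single edge shows that $\theta_c<\pi$. By a theorem of Jiang and Newman \cite{JN}, $\theta_c$ marks the singularity of the free energy that is closest to zero field. Moreover, $\theta_c=0$ exactly when $b\leq b_c(d):=e^{-2\beta_c(d)}$, where $\beta_c(d)$ is the critical inverse temperature.

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $b\in(0,1)$ be rational, and let $K>1$ and $\rho=\pi/8$.
\begin{itemize}
\item[(a)] For every $\lambda\in\CQ\setminus\Ac$ there is an $\mathsf{FPTAS}$ for $Z_\Lambda(\lambda,b)$ on regions of $\ZZ^d$.
\item[(b)] There is a set $U\subseteq\Ac$, open in $\Circ$ and with $\Ac\setminus U$ of Lebesgue measure zero, such that $\LNorm$ and $\LArg$ are $\numP$-hard for every $\lambda\in U\cap\SQ$.
\end{itemize}
\end{theorem}

Part (a) is a standard application of interpolation; the new result is part (b). Since $\SQ$ is dense in $\Circ$, we obtain a computational description of the Curie temperature.

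\begin{corollary}\label{cor:curie}
Let $d\geq2$ and let $b\in(0,1)$ be rational. If $b>b_c(d)$, there is an $\mathsf{FPTAS}$ on regions of $\ZZ^d$ for all $\lambda\in\CQ$ in a neighbourhood of $1$. If $b\leq b_c(d)$, every neighbourhood of $1$ contains a field at which both approximation problems are $\numP$-hard.
\end{corollary}

On the square lattice, for example, the transition is at Onsager's point $b_c(2)=\sqrt2-1$. On all graphs of maximum degree $4$ it is at $b=1/2$ \cite{PetersRegts,BGPR}.

\begin{remark}
Theorem~\ref{thm:main} leaves a closed null subset of $\Ac$ unclassified. Some exceptions are to be expected, since $\lambda=1$ admits a randomised approximation scheme at all temperatures \cite{JS}. We expect hardness at every non-real rational point in the interior of $\Ac$, but we do not prove this. We also do not settle the question, raised in \cite{BGPR}, of a deterministic scheme at $\lambda=1$ at low temperature.
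\end{remark}

\section{Proof outline}

From now on $d\geq2$ and the rational $b\in(0,1)$ are fixed. We write $e_1,\dots,e_d$ for the standard basis of $\ZZ^d$, and call the sets $\{x: x_1=\text{const}\}$ \emph{layers}.

\subsection{Lattice gadgets and their fields}
For a vertex $v$ of $G$, let $Z_{G,+v}$ and $Z_{G,-v}$ be the parts of $Z_G$ in which $v$ has spin $+$ and $-$, respectively. The \emph{field} of $G$ at $v$ is $R_{G,v}=Z_{G,+v}/Z_{G,-v}$. If $G$ is connected and $\lambda\in\Circ$, the field is well defined and lies on $\Circ$; see Lemma~\ref{lem:LY}. Put
\[
g(z)=\frac{z+b}{bz+1},\qquad f(z)=\lambda g(z).
\]
Suppose that $G$ is obtained from disjoint graphs $G_1,G_2$ by adding an edge between vertices $v_1,v_2$ that have fields $R_1,R_2$. Summing over the spins of $v_1,v_2$ gives
\begin{equation}\label{eq:glue}
R_{G,v_2}=R_2\,g(R_1),\qquad Z_G=Z_{G_1,-v_1}Z_{G_2,-v_2}\,(1+bR_1)\bigl(1+R_2\,g(R_1)\bigr).
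\end{equation}
In particular, a path with $j$ vertices has field $f^j(1)$ at its end.

\begin{definition}
A \emph{gadget} is a connected region that contains the origin and lies in the half-space $\{x_1\leq0\}$. The origin is its \emph{root}, and its \emph{field} is the field at the root. A \emph{probe} is a gadget whose only site in the layer $x_1=0$ is the root.
\end{definition}

As in \cite{BGPR}, the plan is to show that the fields of gadgets are dense, to implement them quickly, and to use them in a binary search. The methods of \cite{BGPR} for the first two steps are not available. They obtain density from the chaotic dynamics of $z\mapsto\lambda g(z)^k$, which requires trees of exponential growth. They obtain speed by hanging fixed gadgets from consecutive vertices of a path, and in a lattice these gadgets would overlap. Spacing them out does not help, because for $\lambda$ near $1$ a long bare path contracts almost all of $\Circ$ to a tiny arc.

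\subsection{Density via the free energy}
\begin{theorem}\label{thm:density}
For almost every $\lambda\in\Ac$, the fields of gadgets are dense in $\Circ$.
\end{theorem}

The gadgets here are large boxes that have been half filled in lexicographic order. For $\lambda\in\DD$, adding one site to such a box multiplies the partition function by about $e^{F(\lambda)}$, where $F$ is the free energy. For a finite box and $\lambda\in\Circ$, this factor is a real multiple of $\lambda^{1/2}$. On the other hand, the boundary value of $\lambda^{-1/2}e^{F(\lambda)}$ is \emph{not} real anywhere inside $\Ac$: its argument measures the proportion of zeros between $1$ and $\lambda$. We deduce that, at one of $d$ sites in the top layer, the limiting field has boundary values strictly inside the disc. The finite-volume fields have modulus one on $\Circ$, so they can have such a limit only by oscillating over the whole circle.

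\subsection{Fast implementation via combs}
\begin{theorem}\label{thm:fast}
Let $\lambda_0\in\Circ$ lie outside a certain countable set, and suppose that the fields of gadgets at $\lambda_0$ are dense in $\Circ$. Then for every $\lambda\in\SQ$ close enough to $\lambda_0$ there is an algorithm with the following property. Given $\xi\in\SQ$ and a rational $\varepsilon>0$, it outputs a probe $\Pi$ whose field is within $\varepsilon$ of $\xi$, together with $Z_{\Pi,-0}$, in time polynomial in the bit sizes of $\xi$ and $\varepsilon$.
\end{theorem}

The probe uses just one of the bulky gadgets from Theorem~\ref{thm:density}. On top of it we place a comb with a bounded number of long thin teeth. The field of each tooth ranges over a Cantor set, and together the teeth sweep out a short arc. The bulky gadget moves this arc onto a repelling fixed point, from which it is magnified.

\subsection{The reduction}
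With probes and an approximation oracle, binary search gives the exact field of any gadget. We then show that computing these fields is $\numP$-hard. For this we draw a planar graph in $\ZZ^2$ with all edges of the same length, and interpolate in that length. Each oracle call involves a single probe, attached from outside, so there is always room for it.

\subsection{Outline}
Section~\ref{sec:density} proves Theorem~\ref{thm:density} and Section~\ref{sec:fast} proves Theorem~\ref{thm:fast}. Section~\ref{sec:reduction} gives the reduction and completes the proof of Theorem~\ref{thm:main}.

\section{Boundary values and the proof of Theorem~\ref{thm:density}}\label{sec:density}

\subsection{Consequences of the Lee--Yang theorem}
The Lee--Yang theorem \cite{LY} allows each vertex $u$ its own external field $\lambda_u$, and states that $Z_G\neq0$ if all $\lambda_u\in\DD$. We need a well-known strengthening.

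\begin{lemma}\label{lem:LY}
Let $G$ be connected, let $v$ be a vertex, and let $|\lambda_u|\leq1$ for all $u$. Then $Z_{G,-v}\neq0$ and $|R_{G,v}|\leq|\lambda_v|$. If all $\lambda_u$ equal $\lambda\in\Circ$, then $|R_{G,v}|=1$.
\end{lemma}
\begin{proof}
We use induction on the number of vertices. Note that the conclusion implies $Z_G\neq0$ whenever some external field is in $\DD$. Now $Z_{G,-v}$ is the partition function of $G-v$ with the external fields at the neighbours of $v$ multiplied by $b$. Each component of $G-v$ contains such a neighbour, so $Z_{G,-v}\neq0$.

Write $Z_G=A+\lambda_vB$, where $A=Z_{G,-v}$. The Lee--Yang theorem gives $|B|\leq|A|$ when the other external fields are in $\DD$, and by continuity also when they are in $\overline\DD$. For the last statement, flipping all spins gives $Z_{G,+v}=\lambda^{|V|}\overline{Z_{G,-v}}$.
\end{proof}

The next lemma says that spin-flip symmetry can be tested one site at a time. We write $[d]=\{1,\dots,d\}$ and $S^c=[d]\setminus S$.

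\begin{lemma}\label{lem:real}
Suppose that $\sum_{S\subseteq[d]}p_S\prod_{j\in S}z_j$ has no zeros in $\DD^d$ and that $\sum_Sp_S=1$. If $m_j:=\sum_{S\ni j}p_S$ has real part $\frac12$ for every $j$, then $p_{S^c}=\overline{p_S}$ for every $S$.
\end{lemma}
\begin{proof}
Consider
\[
q(t)=\sum_Sp_S\prod_{j\in S}(1+it_j)\prod_{j\notin S}(1-it_j).
\]
The map $t\mapsto\frac{1+it}{1-it}$ sends the upper half-plane to $\DD$, so $q(t)\neq0$ when all $\Imag t_j>0$. Also $q(0)=1$, and $\partial_jq(0)=i(2m_j-1)$ is real.

Fix $a\in(0,\infty)^d$ and factor $q(sa)=\prod_k(1-s/r_k)$. Each root has $\Imag r_k\leq0$, so $\Imag(1/r_k)\geq0$. The sum $\sum_k1/r_k=-\sum_ja_j\partial_jq(0)$ is real. Hence every $r_k$ is real, and so is $q(a)$. Thus $q$ is real on the positive orthant and has real coefficients. Conjugating the coefficients exchanges the products indexed by $S$ and $S^c$. These $2^d$ products are linearly independent, and the lemma follows.
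\end{proof}

\subsection{The free energy}
Let $B_n=\{-n,\dots,n\}^d$, and let $\preceq$ be the lexicographic order on $\ZZ^d$ with the first coordinate most significant. Define
\[
\Lambda_n=\{x\in B_n:x\preceq0\},\qquad Q_n(\lambda)=Z_{\Lambda_n}/Z_{\Lambda_n\setminus\{0\}}.
\]
The region $\Lambda_n$ is a gadget. Let $\nu_n$ be the uniform probability measure on the zeros of $Z_{B_n}$, counted with multiplicity.

\begin{lemma}\label{lem:kink}
The measures $\nu_n$ converge weakly to a probability measure $\nu$ on $\Circ$ that is invariant under conjugation. Put
\[
F(\lambda)=\int\log(1-\lambda\overline\zeta)\,d\nu(\zeta),\qquad\lambda\in\DD.
\]
Then each Taylor coefficient of $Q_n$ at $0$ converges to the corresponding coefficient of $e^F$.
\end{lemma}
\begin{proof}
Splitting the set of plus spins into components makes $Z_\Lambda$ a polymer partition function. The polymers are the connected sets $S\subseteq\Lambda$, with weight $\lambda^{|S|}b^{e(S,\Lambda\setminus S)}$, where $e(\cdot,\cdot)$ counts edges. By the formal cluster expansion \cite[Chapter 5]{FV}, the coefficient of $\lambda^k$ in $\log Z_\Lambda$ is a sum over clusters of total size $k$. A cluster that contains neither $v$ nor a neighbour of $v$ has the same weight in $\Lambda$ and in $\Lambda\setminus\{v\}$. Hence the coefficient of $\lambda^k$ in $\log(Z_\Lambda/Z_{\Lambda\setminus\{v\}})$ depends only on $(\Lambda-v)\cap B_{k+1}$. In particular, the coefficient of $\lambda^k$ in $\log Q_n$ has the same value $c_k$ for all $n>k$.

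Write $\log Z_{B_n}$ as a telescoping sum, adding the sites in lexicographic order. Each site of $B_{n-k-1}$ contributes $c_k$ to the coefficient of $\lambda^k$, and each other site contributes an amount bounded independently of $n$. So the coefficient of $\lambda^k$ in $|B_n|^{-1}\log Z_{B_n}$ tends to $c_k$. That coefficient equals $-\frac1k\int\overline\zeta^{\,k}d\nu_n$. Hence the $\nu_n$ converge weakly, and $F=\sum_kc_k\lambda^k$. The invariance under conjugation holds because $Z_{B_n}$ has real coefficients.
\end{proof}

We use the following result, stated in our notation.

\begin{theorem}[{Jiang and Newman \cite[Theorem 1]{JN}}]\label{thm:JN}
The largest disc around $h=0$ to which the function $h\mapsto\lim_n|B_n|^{-1}\log Z_{B_n}(e^{2h},b)$ of a real variable extends analytically has radius $\theta_c/2$. Moreover, $\theta_c>0$ if and only if $b>b_c(d)$.
\end{theorem}

\begin{lemma}\label{lem:phase}
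Let $\theta\in(\theta_c,\pi)$ be such that $e^{i\theta}$ is not an atom of $\nu$. Then, as $r\uparrow1$, the quantity $\theta/2-\Imag F(re^{i\theta})$ tends to a limit in $(0,\pi/2]$.
\end{lemma}
\begin{proof}
Write $\zeta=e^{i\varphi}$ and regard $\nu$ as an even measure on $[-\pi,\pi]$. The principal argument of $1-e^{i(\theta-\varphi)}$ is $(\theta-\varphi-\pi)/2$ for $\varphi<\theta$, and $(\theta-\varphi+\pi)/2$ for $\varphi>\theta$. By bounded convergence and evenness,
\[
\lim_{r\uparrow1}\Imag F(re^{i\theta})=\frac\theta2-\frac\pi2\,\nu(|\varphi|<\theta).
\]
It remains to show that $\nu(|\varphi|<\theta)>0$. If not, then $\int\log(1-e^{2h}\overline\zeta)\,d\nu(\zeta)$ is analytic in the strip $|\Imag h|<\theta/2$. For real $h\ne0$ it is real and equals the limit in Theorem~\ref{thm:JN}, and by continuity the same holds at $h=0$. This contradicts $\theta>\theta_c$.
\end{proof}

\subsection{From boundary values to density}
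We use two classical facts \cite{Garnett}. First, a bounded analytic function $R$ on $\DD$ has radial limits $R^*$ almost everywhere on $\Circ$, and these are almost everywhere non-zero unless $R\equiv0$. Second, the Poisson integral of a bounded function on $\Circ$ converges radially to that function almost everywhere. The next lemma is a variant of L\"owner's lemma. Similar value-distribution arguments are used for Schr\"odinger operators \cite{BP}.

\begin{lemma}\label{lem:lowner}
Let $R_n$ be analytic near $\overline\DD$, with $R_n(\DD)\subseteq\DD$ and $R_n(\Circ)\subseteq\Circ$, and suppose that $R_n\to R$ locally uniformly in $\DD$. Then, for almost every $\lambda\in\Circ$ with $|R^*(\lambda)|<1$, the set $\{R_n(\lambda):n\geq1\}$ is dense in $\Circ$.
\end{lemma}
\begin{proof}
Fix an open arc $J$, and let $E$ be the set of $\lambda\in\Circ$ such that $R_n(\lambda)\notin J$ for all $n$. Since $\Circ$ has a countable base of arcs, it suffices to show that $|R^*|=1$ almost everywhere on $E$.

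Take a continuous function $\psi:\Circ\to[0,1]$ that vanishes outside $J$ but not identically, and extend it harmonically to $\DD$. The extension is positive on $\DD$. Let $\omega$ be the Poisson integral of the indicator of $\Circ\setminus E$. The function $\psi\circ R_n$ is harmonic in $\DD$, continuous on $\overline\DD$, at most $1$, and zero on $E$. So $\psi\circ R_n\leq\omega$ in $\DD$, and in the limit $\psi\circ R\leq\omega$. Taking radial limits gives $\psi(R^*)=0$ almost everywhere on $E$. Hence $|R^*|=1$ almost everywhere on $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The neighbours of the origin in $\Lambda_n$ are $-e_1,\dots,-e_d$. Put $u_1=0$, and $u_j=-e_j$ for $2\leq j\leq d$. These $d$ sites lie in the top layer. So each $R_{n,j}:=R_{\Lambda_n,u_j}$ is the field of a gadget, namely of $\Lambda_n-u_j$.

For $S\subseteq[d]$, let $Z_{n,S}$ be the part of $Z_{\Lambda_n}$ in which $u_j$ has spin $+$ exactly for $j\in S$. Put $a_{n,S}=Z_{n,S}/Z_{n,\emptyset}$. Let $\lambda\in\DD$, and apply the Lee--Yang theorem with external field $\lambda z_j$ at $u_j$. It shows that $Z_{n,\emptyset}\neq0$, and that
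\begin{equation}\label{eq:table}
\sum_Sa_{n,S}(\lambda)\prod_{j\in S}z_j\neq0\qquad\text{for all }z\in\DD^d.
\end{equation}
Setting $z_j=z$ for $j\in S$ and $z_j=0$ otherwise gives a polynomial with no roots in $\DD$, constant term $1$ and top coefficient $a_{n,S}$. Hence $|a_{n,S}|\leq1$. By Montel's theorem we may pass to a subsequence along which $a_{n,S}\to a_S$ and $R_{n,j}\to R_j$ locally uniformly in $\DD$, for all $S$ and $j$. The limits satisfy
\begin{equation}\label{eq:Rj}
\sum_{S\ni j}a_S=R_j\sum_{S\not\ni j}a_S.
\end{equation}

Next we express $Z_{\Lambda_n\setminus\{0\}}$ through the $Z_{n,S}$. Let $\chi(S)$ be $1$ if $1\in S$ and $0$ otherwise. Let $\delta(S)$ be the number of $j\geq2$ for which exactly one of $1,j$ lies in $S$. The origin contributes $\lambda^{\chi(S)}b^{\delta(S)}$ to the weight of a configuration, times the weight of the edge to $-e_1$. That last weight sums to $1+b$ over the spin of the origin, whatever the spin of $-e_1$ is. Therefore
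\[
(1+b)\,Z_{\Lambda_n\setminus\{0\}}=\sum_SZ_{n,S}\,\lambda^{-\chi(S)}b^{-\delta(S)}.
\]
Multiply by $Q_n/Z_{n,\emptyset}$ and take the limit of each Taylor coefficient, using Lemma~\ref{lem:kink} and the fact that $a_{n,S}(0)=0$ for $S\neq\emptyset$. This gives
\begin{equation}\label{eq:identity}
(1+b)\sum_Sa_S(\lambda)=e^{F(\lambda)}\sum_Sa_S(\lambda)\,\lambda^{-\chi(S)}b^{-\delta(S)},\qquad\lambda\in\DD.
\end{equation}

The function $\sum_Sa_S$ is bounded and equals $1$ at $0$. So almost every $\theta\in(\theta_c,\pi)$ has the following properties at $\lambda=e^{i\theta}$: the radial limits $a_S^*$ and $R_j^*$ exist; $\sum_Sa_S^*\neq0$; the point $\lambda$ is not an atom of $\nu$; and, by Lemma~\ref{lem:lowner}, the set $\{R_{n,j}(\lambda)\}_n$ is dense for each $j$ with $|R_j^*|<1$. Fix such a $\theta$. It suffices to show that $|R_j^*|<1$ for some $j$.

Suppose instead that $|R_j^*|=1$ for all $j$. Put $p_S=a_S^*/\sum_Ta_T^*$ and $m_j=\sum_{S\ni j}p_S$. By \eqref{eq:table}, Hurwitz's theorem and $a_\emptyset=1$, the polynomial with coefficients $p_S$ has no zeros in $\DD^d$. By \eqref{eq:Rj} we have $|m_j|=|1-m_j|$, that is, $\Real m_j=\frac12$. Lemma~\ref{lem:real} gives $p_{S^c}=\overline{p_S}$. Now \eqref{eq:identity} yields
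\[
\lim_{r\uparrow1}\,(1+b)\,e^{i\theta/2-F(re^{i\theta})}=\sum_Sp_S\,e^{i\theta(1/2-\chi(S))}\,b^{-\delta(S)}.
\]
On the right, the terms for $S$ and $S^c$ are conjugate, so the sum is real. On the left, the modulus is at least $\frac12$ because $\Real F\leq\log2$, and the argument lies in $(0,\pi/2]$ by Lemma~\ref{lem:phase}. This is a contradiction. The lower half of $\Ac$ follows by conjugation.
\end{proof}

\section{Fast implementation of fields}\label{sec:fast}

In this section, lengths and derivatives on $\Circ$ are taken with respect to the angle.

\subsection{Links}
A \emph{link} of height $\ell$ is a region in $\{1\leq x_1\leq\ell\}$ that induces a tree, contains the \emph{spine} $e_1,2e_1,\dots,\ell e_1$, and has no other site in the layers $x_1=1$ and $x_1=\ell$. The only edge between a gadget and a link is $\{0,e_1\}$. Their union, translated by $-\ell e_1$, is a probe; we say that the link has been \emph{stacked} on the gadget.

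By \eqref{eq:glue}, stacking changes the field by a composition of copies of $f$ and rotations. This is a M\"obius automorphism of $\DD$ that depends continuously on $\lambda\in\Circ$. We use the same letter for a link and its map. Links can be composed, and $f$ is the link of height $1$.

The map $f$ has matrix $\left(\begin{smallmatrix}\lambda&\lambda b\\b&1\end{smallmatrix}\right)$, for which
\begin{equation}\label{eq:trace}
\frac{\tr^2}{\det}=\frac{2(1+\Real\lambda)}{1-b^2}.
\end{equation}
Call $\lambda\in\Circ$ \emph{exceptional} if $\lambda^4=1$ or if the ratio of the eigenvalues of this matrix is a root of unity. By \eqref{eq:trace}, the exceptional set is countable; it is the set excluded in Theorem~\ref{thm:fast}. For non-exceptional $\lambda$, the map $f$ is either hyperbolic, with an attracting and a repelling fixed point on $\Circ$, or conjugate to an irrational rotation. In both cases $f$ and $f^2$ have the same fixed points, and $f(1)=\lambda\neq1$. Hence
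\begin{equation}\label{eq:distinct}
\gamma_j:=g(f^j(1)),\quad j=0,1,2,\qquad\text{are distinct, and }\gamma_0=1.
\end{equation}

\begin{lemma}\label{lem:links}
For non-exceptional $\lambda$ there are links $h,k$ in the plane of $e_1,e_2$, contained in $\{0\leq x_2\leq2\}$, with the following properties. The map $h$ is hyperbolic, with attracting fixed point $\alpha$ and repelling fixed point $\alpha'$, and $k(\alpha)\notin\{\alpha,\alpha'\}$.
\end{lemma}
\begin{proof}
For $j=1,2$, let $k_j$ be the link of height $3$ that has a path of $j$ sites attached to $2e_1$ in direction $e_2$. Its map is $k_j(z)=f(\gamma_jf^2(z))$.

If $f$ is hyperbolic, take $h=f$. Then $k_j(\alpha)=f(\gamma_j\alpha)$. By \eqref{eq:distinct}, $\gamma_j\alpha\notin\{\alpha,\alpha'\}$ for some $j\in\{1,2\}$, and we take $k=k_j$.

Otherwise, conjugate by an automorphism of $\DD$ so that $f$ has matrix $\operatorname{diag}(e^{i\phi},e^{-i\phi})$, with $\phi/\pi$ irrational. The rotation $z\mapsto\gamma_1z$ becomes a matrix $\left(\begin{smallmatrix}p&q\\\overline q&\overline p\end{smallmatrix}\right)$ with $|p|^2-|q|^2=1$. The only fixed point of this rotation in $\DD$ is $0$, and $f(0)\neq0$. Hence $q\neq0$ and $|p|>1$. The map $f^ak_1$ has trace $\pm2\Real(e^{i(a+3)\phi}p)$, which exceeds $2$ in absolute value for some $a\geq0$. So $h=f^ak_1$ is hyperbolic. As $f$ has no periodic points on $\Circ$, one of $k=f$ and $k=f^2$ works.
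\end{proof}

\subsection{Combs}
A \emph{tooth} is a probe obtained from a straight path of one or two sites in direction $e_1$ by stacking copies of $h$ and $k$. Given $N$ teeth, we form a link of height $4N+1$, called a \emph{comb}. It consists of the spine and, for $i=1,\dots,N$, the image of the $i$-th tooth under
\[
(x_1,x_2)\mapsto(4i-2+x_2,\;1-x_1).
\]
Different teeth are then non-adjacent, and each tooth is joined to the spine by one edge at its root. Suppose that the teeth have fields $t_1,\dots,t_N$ and that the comb is stacked on a gadget with field $z$. We denote the resulting field by $\Phi(t_1,\dots,t_N;z)$. It is obtained from $z$ by applying copies of $f$ and the rotations by $g(t_i)$. So $\Phi:\Circ^{N+1}\to\Circ$ is smooth, has positive partial derivatives, and is a homeomorphism in $z$.

The proof below uses the classical principle that a sum of sufficiently many Cantor sets contains an interval; see, for example, \cite{Astels}. Covering arguments with contracting maps were used to implement fields in \cite{BGGS,BGPR}.

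\begin{proof}[Proof of Theorem~\ref{thm:fast}]
We first make finitely many choices at $\lambda_0$, then observe that they work for nearby $\lambda$, and finally give the algorithm.

\smallskip\noindent\textbf{The teeth.}
Take $h,k,\alpha,\alpha'$ from Lemma~\ref{lem:links}. Choose a closed arc $J$ with $\alpha$ in its interior and $\alpha'\notin J\cup k(J)$. For large $m$, both $\phi_0=h^m$ and $\phi_1=h^mk$ map $J$ into its interior and have derivative less than $\frac12$ on $J$. Their fixed points in $J$ are distinct, because $\phi_0(\alpha)=\alpha\neq\phi_1(\alpha)$. Let $I\subset J$ be the closed arc between these fixed points. For a binary word $w=w_1\cdots w_n$, put $\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_n}$ and $I_w=\phi_w(I)$. Then $I_{w0}$ and $I_{w1}$ are subarcs of $I_w$; one contains its left endpoint and the other its right endpoint.

The maps $\phi_0,\phi_1$ contract $J$, and the logarithms of their derivatives are Lipschitz. So the ratio of the values of $\phi_w'$ at two points of $J$ is bounded independently of $w$. Hence there is $\eta>0$ such that, for all $w$ and $a\in\{0,1\}$,
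\begin{equation}\label{eq:distortion}
\eta|I_w|\leq|I_{wa}|\leq\tfrac12|I_w|,\qquad\eta|\phi_w(J)|\leq|I_w|.
\end{equation}
The same $\eta$ works for all $\lambda$ near $\lambda_0$, where $I$ is always the arc between the fixed points.

One of $f(1),f^2(1)$ differs from $\alpha'$. Stacking enough copies of $h$ on the corresponding path gives a tooth with field in the interior of $J$. Stacking $\phi_w$ on that gives a tooth $T_w$ with $O(|w|+1)$ sites and field in $\phi_w(J)$.

\smallskip\noindent\textbf{The comb.}
Fix $N$ with $(N-1)\eta\geq8$. Let $z_0$ satisfy $\Phi(\alpha,\dots,\alpha;z_0)=\alpha'$, and let $c_i>0$ be the value of $\partial\Phi/\partial t_i$ at this point. A \emph{box} is a product $X=I_{w^1}\times\dots\times I_{w^N}$. Its \emph{weighted sides} are the numbers $c_i|I_{w^i}|$. The box is \emph{balanced} if its smallest weighted side is at least $\eta/2$ times its largest.

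For small $s>0$, by \eqref{eq:distortion} there is a box $X_0$, given by words $0\cdots0$, whose weighted sides all lie in $[\eta s,s]$. It has $(\alpha,\dots,\alpha)$ as a corner. Let $t^*$ be its centre, and let $z^*$ satisfy $\Phi(t^*;z^*)=\alpha'$. Then $z^*\to z_0$ as $s\to0$. Fix a small $s$, and use the density assumption to fix a gadget $\Gamma$ whose field $z$ is very close to $z^*$. Then
\begin{equation}\label{eq:derivs}
c_i/2<\partial\Phi/\partial t_i<2c_i\quad\text{on }X_0\times\{z\},
\end{equation}
and $A=\Phi(X_0;z)$ is a short arc with $\alpha'$ in its interior.

As $r\to\infty$, the complement of $h^r(A)$ shrinks to $\alpha$, and the complement of $kh^r(A)$ shrinks to $k(\alpha)\neq\alpha$. So we may fix $r\geq1$ such that
\begin{equation}\label{eq:cover}
\text{the interiors of $h^r(A)$ and $kh^r(A)$ cover $\Circ$.}
\end{equation}

Keep $\Gamma$, the links, the words defining $X_0$ and the constants $c_i$ fixed, and let $\lambda$ vary. All maps, fields and arcs above vary continuously. So, for $\lambda$ near $\lambda_0$, the box $X_0$ is balanced, the field of $T_w$ is in $\phi_w(J)$, and \eqref{eq:distortion}--\eqref{eq:cover} hold. Fix such a $\lambda\in\SQ$, and drop $z$ from the notation.

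\smallskip\noindent\textbf{Refining a box.}
Let $X\subseteq X_0$ be a balanced box with largest weighted side $M$. Choose any $i$ with $c_i|I_{w^i}|\geq M/2$. Let $X^-$ and $X^+$ be the two boxes obtained by appending a letter to $w^i$, where $X^-$ keeps the left endpoint of $I_{w^i}$. By \eqref{eq:distortion}, both are balanced. We claim that
\begin{equation}\label{eq:refine}
\Phi(X)=\Phi(X^-)\cup\Phi(X^+).
\end{equation}
Since $\Phi$ is increasing in each variable, the arc $\Phi(X^-)$ contains the left endpoint of $\Phi(X)$, and the arc $\Phi(X^+)$ contains the right endpoint. It remains to show that these two arcs meet. Let $t^-\in X^-$ be the corner of $X$ with coordinate $i$ at its left endpoint and all others at their right endpoints. Let $t^+\in X^+$ be the opposite corner. By \eqref{eq:derivs}, the signed angle from $\Phi(t^+)$ to $\Phi(t^-)$ is at least
\[
\sum_{j\neq i}\tfrac12c_j|I_{w^j}|-2c_i|I_{w^i}|\;\geq\;(N-1)\frac{\eta M}{4}-2M\;\geq\;0.
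\]
This proves \eqref{eq:refine}.

\smallskip\noindent\textbf{The algorithm.}
Given $\xi$, use \eqref{eq:cover} to choose $\psi\in\{h^r,kh^r\}$ with $\xi':=\psi^{-1}(\xi)\in A$. Starting from $X_0$, apply \eqref{eq:refine} repeatedly, each time keeping a box whose image contains $\xi'$. The largest weighted side halves within every $O(N)$ steps. So after $O(\log(2+1/\varepsilon))$ steps we have a box $\prod_iI_{w^i}$ whose sides are at most any prescribed constant times $\varepsilon$.

Output the probe obtained by stacking on $\Gamma$ first the comb with teeth $T_{w^1},\dots,T_{w^N}$ and then $\psi$. The field of $T_{w^i}$ is within $|I_{w^i}|/\eta$ of every point of $I_{w^i}$, and $\Phi$ and $\psi$ are Lipschitz. So the field of the probe is within $\varepsilon$ of $\xi$.

Choosing $i$ needs the sides only up to a constant factor. The endpoints of the arcs $\Phi(X)$ lie in a fixed number field and have polynomial size, so membership of $\xi'$ can be decided exactly in polynomial time. Finally, the probe is a tree attached to the fixed graph $\Gamma$, so $Z_{\Pi,-0}$ is computable in polynomial time.
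\end{proof}

\section{Reduction}\label{sec:reduction}

Throughout this section $\lambda\in\SQ$ is non-exceptional. In particular, it is not a root of unity.

\subsection{From approximation to exact fields}
The following binary search is of the kind used in \cite{GJ,GG,BGGS,BGPR}.

\begin{lemma}\label{lem:search}
Suppose that the algorithm of Theorem~\ref{thm:fast} exists at $\lambda$. Let $K>1$ and $\rho=\pi/8$. With an oracle for either $\LNorm$ or $\LArg$, the field of any gadget can be computed exactly in polynomial time.
\end{lemma}
\begin{proof}
Let the gadget $\Lambda$ have field $R$, and put $y^*=-1/R\in\Circ$. Take a probe $\Pi$ with field $\xi$ and reflect it by $x_1\mapsto1-x_1$. The only edge between $\Lambda$ and the reflected probe joins their roots. By \eqref{eq:glue}, their union has partition function
\[
Z_{\Pi,-0}\,(1+b\xi)\cdot C\,(y-y^*),\qquad\text{where }y=g(\xi)\text{ and }C=Z_{\Lambda,+0}\neq0.
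\]
The first two factors are non-zero and can be computed exactly, so we divide them out. The oracle thus approximates the norm or the argument of $C(y-y^*)$, unless $y=y^*$. The constant $C$ does not depend on the probe. By Theorem~\ref{thm:fast}, we can place $y$ anywhere on $\Circ$ with exponential precision.

Suppose we know that $y^*\in\{e^{it}:a\leq t\leq a+\ell\}$; initially $a=0$ and $\ell=7$. Let $M$ be a large constant and $\delta=\ell/M$. Query points $y_j$ within $\delta/10$ of $e^{i(a+j\delta)}$, for $j=-1,\dots,M+1$.

For the norm oracle, select the $j$ with the smallest answer. Some query point other than $y^*$ is within $2\delta$ of $y^*$. Comparing with it gives $|y_j-y^*|\leq2K^2\delta$. This bound also holds if $y_j=y^*$.

For the argument oracle, we measure differences modulo $2\pi$ and use
\[
e^{it}-e^{it^*}=2i\,e^{i(t+t^*)/2}\sin\bigl((t-t^*)/2\bigr).
\]
If $y^*$ is not on the short closed arc from $y_j$ to $y_{j+1}$, then the answers at these points differ by at most $\pi/4+O(\delta)<\pi/3$. On the other hand, $y^*$ lies strictly between two query points whose indices differ by at most $2$. The answers at those points differ by at least $3\pi/4-O(\delta)>2\pi/3$. So some two consecutive answers differ by more than $\pi/3$, and any such pair encloses $y^*$.

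In both cases we have confined $y^*$ to an arc of length $O(\delta)$, which is at most $\ell/2$ for large $M$. The real and imaginary parts of $R$ are rationals with $O(|\Lambda|)$ bits. So after $O(|\Lambda|)$ rounds we can recover them by continued fractions \cite[Corollary 6.3a]{Schrijver}.
\end{proof}

\subsection{Exact fields are hard}
Call a multigraph \emph{admissible} if it is connected, planar and loopless, and has maximum degree at most $3$. Let $H^{(L)}$ be obtained from $H$ by replacing each edge by a path with $L$ edges.

\begin{lemma}\label{lem:draw}
Let $H$ be admissible, let $v$ be a vertex of degree at most $2$, and let $n\geq1$. In time polynomial in $n$ and the size of $H$, one can find $n$ distinct integers $L$ and, for each of them, a gadget that consists of $H^{(L)}$ and a pendant path from $v$ to the root.
\end{lemma}
\begin{proof}
Attach a pendant edge to $v$, and choose a planar embedding in which it lies in the outer face. By \cite{Tamassia}, this embedding can be realised in polynomial time in $\ZZ^2$, with the edges drawn as internally disjoint lattice paths of polynomial length. After refining the grid, prolong the pendant edge through the outer face until its end is the unique point with largest first coordinate. Let $\ell_e$ be the length of the path for an edge $e$ of $H$, and let $\ell=\max_e\ell_e$.

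Scale the drawing by $s=72(\ell+n)$. The result is an induced subgraph made of straight segments of length $s$. For each edge of $H$, pick one of its segments, say from $(0,0)$ to $(s,0)$; vertical segments are treated with the coordinates exchanged. At each position $a=s/3+4i$ with $0\leq i<s/12$, we may insert a detour of any height $1\leq j\leq s/6$. The detour replaces the site $(a+1,0)$ by
\[
(a,1),\dots,(a,j),\ (a+1,j),\ (a+2,j),\dots,(a+2,1).
\]
It adds $2j$ to the length. Detours are not adjacent to each other or to other segments, so the subgraph stays induced. We can therefore lengthen each edge by any even number up to $s^2/36$. All the lengths $s\ell_e$ are even, and $s\ell+2n\leq s^2/36$. So all edges can be given length $L$, for each $L\in\{s\ell+2,s\ell+4,\dots,s\ell+2n\}$. Finally, translate the end of the pendant path to the origin.
\end{proof}

The next proof uses interpolation along paths, as in \cite{Vadhan}. Rational interpolation was used for ratios of Ising partition functions in \cite{SS}.

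\begin{lemma}\label{lem:exact}
Computing the field of a given gadget exactly is $\numP$-hard.
\end{lemma}
\begin{proof}
Kowalczyk and Cai \cite[Theorem 1.1]{KC} consider planar $3$-regular graphs in which an edge has weight $a$, $1$ or $a'$ according as $0$, $1$ or $2$ of its ends have spin $+$. They show that the partition function is $\numP$-hard whenever $aa'\notin\{0,\pm1\}$ and $(aa')^3\neq\bigl((a^3+a'^3)/2\bigr)^2$. Up to a known factor, $Z_H(\lambda,b)$ is the case $a=\lambda^{-1/3}/b$, $a'=\lambda^{1/3}/b$. The conditions hold because $b\in(0,1)$ and $\lambda\neq\pm1$. Loops can be deleted and components treated separately. So it suffices to compute $Z_H(\lambda,b)$ for admissible $H$, using an oracle for fields.

\smallskip\noindent\textbf{A formal edge.}
Let $B=\left(\begin{smallmatrix}1&b\\b&1\end{smallmatrix}\right)$ and $D=\operatorname{diag}(\lambda,1)$. Summing over the inner spins of a path with $L$ edges gives the matrix $B(DB)^{L-1}$. The matrix $DB$ is the matrix of $f$. Write $DB=\mu_1P_1+\mu_2P_2$ with spectral projections $P_1,P_2$. By assumption $\mu=\mu_2/\mu_1$ is not a root of unity. Put $M(x)=B(P_1+xP_2)$. Then
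\[
M(\mu^{L-1})=\mu_1^{1-L}B(DB)^{L-1}\qquad\text{for all }L\in\ZZ.
\]
In particular $M(x)$ is symmetric, $M(1)=B$ and $M(\mu^{-1})=\mu_1D^{-1}$.

For admissible $H=(V,E)$, let $Y_H(x)$ be the partition function with external field $\lambda$ and edge matrix $M(x)$. Define $Y_{H,\pm v}(x)$ accordingly. These are polynomials of degree at most $|E|$ over a fixed number field, with coefficients of polynomial size. We have $Y_H(1)=Z_H(\lambda,b)$. Also $Y_H$ is not the zero polynomial, since $Y_H(\mu^{-1})=\mu_1^{|E|}(1+\lambda^{|V|-|E|})\neq0$.

Let $v$ have degree at most $2$. We claim that the \emph{formal field} $Y_{H,+v}/Y_{H,-v}$ can be computed as a rational function of $x$. At $x=\mu^{L-1}$ with $L\geq1$, its denominator is non-zero by Lemma~\ref{lem:LY}, and its value is the field of $H^{(L)}$ at $v$. A pendant path changes this field by a known power of $f$. So Lemma~\ref{lem:draw} and the oracle give the values at $2|E|+1$ distinct points. These values determine the rational function, and we find it by solving a linear system.

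\smallskip\noindent\textbf{Adding one edge at a time.}
We compute $Y_{H'}$ directly for a spanning tree $H'$ of $H$, and then add the remaining edges. Suppose that $Y_{H'}$ is known and that $uv$ is the next edge. Then $H'$ is admissible, and $u\neq v$ have degree at most $2$ in $H'$. Let $T_{\sigma\tau}(x)$ be the part of $Y_{H'}$ in which $u,v$ have spins $\sigma,\tau$. Since $Y_{H'+uv}=\sum_{\sigma,\tau}T_{\sigma\tau}M_{\sigma\tau}$, it suffices to find the matrix $T$. The entries of $T$ sum to the known non-zero polynomial $Y_{H'}$, so it suffices to find $T$ up to a scalar rational function.

For $j=0,1,2$, attach to $u$ a pendant path with $j$ formal edges. The graph stays admissible, so we can compute its formal field at $v$. This equals
\[
\frac{T_{++}\,y_j+T_{-+}}{T_{+-}\,y_j+T_{--}},
\]
where $y_j(x)$ is a known rational function with $y_j(1)=\gamma_j$. By \eqref{eq:distinct}, the $y_j$ are distinct. If the three formal fields are not all equal, then $T$ is invertible. We then know a M\"obius map at three points, which determines $T$ up to a scalar. If they are all equal, then $T$ has rank one. It is then determined up to a scalar by the formal fields of $H'$ at $u$ and at $v$.

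After at most $|E|$ such steps we have $Y_H$, and we output $Y_H(1)$.
\end{proof}

\subsection{Proof of our main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $|\lambda|\neq1$, part (a) is contained in \cite{LSS}. Let $\lambda\in\SQ\setminus\Ac$. By the Lee--Yang theorem and the definition of $\theta_c$, all zeros of all $Z_\Lambda$ lie in the closed set $\Ac$. So a fixed neighbourhood of the segment $[0,\lambda]$ is zero-free. On bounded-degree graphs, the first $O(\log(|\Lambda|/\varepsilon))$ Taylor coefficients of $\log Z_\Lambda$ can be computed in polynomial time \cite{PatelRegts,LSS}. Barvinok's method \cite[Section 2.2]{Barvinok} then gives an $\mathsf{FPTAS}$, exactly as in \cite{PetersRegts}.

For part (b), Theorem~\ref{thm:density} shows that almost every $\lambda_0\in\Ac$ satisfies the hypotheses of Theorem~\ref{thm:fast}. Let $U'$ be the union of the resulting open neighbourhoods, intersected with the interior of $\Ac$. Then $U'$ is open and has full measure in $\Ac$.

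Only finitely many points of $\SQ$ are exceptional. Indeed, if the eigenvalue ratio $\mu$ is a root of unity, then the quantity in \eqref{eq:trace} equals $2+\mu+\mu^{-1}$. This is an algebraic integer in $[0,4]$, and it is rational when $\lambda\in\SQ$, so it lies in $\{0,1,2,3,4\}$. Let $U$ be $U'$ with these finitely many points removed. For $\lambda\in U\cap\SQ$, Lemmas~\ref{lem:search} and~\ref{lem:exact} show that both problems are $\numP$-hard.
\end{proof}

Corollary~\ref{cor:curie} follows from Theorems~\ref{thm:main} and~\ref{thm:JN}.

\end{document}
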